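\documentclass[a4paper]{article}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hl}{\tilde{\Lambda}}

\begin{document}

\title{Algebraicity of compact arc-symmetric sets \\ and its failure for noncompact Nash sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact arc-symmetric semialgebraic set is semialgebraically homeomorphic to a real algebraic set. The homeomorphism and its inverse are arc-analytic, and finitely many arc-symmetric subsets can be made algebraic at the same time. This removes the cobordism hypothesis from the algebraization theorem of Ghiloni and Tancredi and extends that theorem beyond Nash sets. We then show that compactness is essential: there is a Nash set of dimension four, a connected component of a real algebraic set, which is not homeomorphic to any real algebraic set. Thus the algebraization problem for Nash sets has a negative answer in general. Four is the least dimension in which this can happen.
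\end{abstract}


\section{The algebraization problem: earlier work}

By the theorems of Nash \cite{Na} and Tognoli \cite{To}, every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set. Nash realized the manifold as a union of connected components of an algebraic set, and Tognoli used cobordism to remove the other components. For singular spaces, the removal of unwanted components is much harder.

Akbulut and King characterized topologically the real algebraic sets with isolated singularities \cite{AK1} and those of dimension at most three \cite{AK}. Their method is to present a space by a resolution tower, which is a system of manifolds glued along maps defined on normal crossing divisors. They make the tower algebraic and then blow it down. In higher dimension, McCrory and Parusi\'nski \cite{MP1,MP2} found a large number of local conditions satisfied by all real algebraic sets. Nash sets satisfy these conditions too, and Ghiloni and Tancredi \cite{GT} singled out the following question.

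\vspace{1em}
\noindent\textsl{Algebraization problem.} \textit{Does every Nash set admit a semialgebraic homeomorphism onto a real algebraic set?}
\vspace{1em}

The known positive answers include the following.
\begin{itemize}
\item[(K1)] The main theorem of \cite{GT} gives a positive answer for the compact Nash sets that are strongly asymmetric Nash cobordant to a compact real algebraic set. It is conjectured there that all compact Nash sets have this property. Products of compact Nash sets with spheres had been treated in \cite{TT}.
\item[(K2)] Every arc-symmetric semialgebraic set of dimension at most three, compact or not, is homeomorphic to a real algebraic set. This is deduced in \cite[Section~5]{MP3} from the theorem of Akbulut and King.
\end{itemize}

The arc-symmetric sets in (K2) were introduced by Kurdyka \cite{Ku}. They include the closed Nash sets, but they need not be analytic, even locally. The closure of the two-dimensional part of the Cartan umbrella $z(x^2+y^2)=x^3$ is an example. The approach of \cite{GT} begins with a union of connected components of an algebraic set, so it does not apply to such sets.

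There are related results on germs and on coefficients. Mostowski \cite{Mo} proved that analytic set germs are homeomorphic to algebraic ones. Ghiloni and Savi \cite{GS} constructed models over $\mathbb{Q}$ for closed manifolds and for algebraic sets with isolated singularities.


\section{The results}

We answer the algebraization problem in this paper. For compact sets the answer is positive, even in the arc-symmetric category and for a finer equivalence relation. For noncompact Nash sets it is negative.

We follow the terminology of \cite{BCR}. As in \cite{GT}, a \emph{Nash set} is the zero set of finitely many Nash functions on an open semialgebraic subset of some $\R^n$. A semialgebraic set \emph{has an algebraic structure} if it is semialgebraically homeomorphic to a real algebraic set.

\begin{Def}
A semialgebraic set $X\subset\R^n$ is \emph{arc-symmetric} if every analytic arc $\gamma:(-1,1)\to\R^n$ with $\gamma((-1,0))\subset X$ lies entirely in $X$. A map $h:X\to\R^m$ is \emph{arc-analytic} if $h\circ\gamma$ is analytic for every analytic arc $\gamma$ in $X$.
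\end{Def}

Arc-symmetric sets are closed, and Nash sets that are closed in $\R^n$ are arc-symmetric. Every Nash set is Nash isomorphic to a closed one (see \cite[Section~2.7]{BCR}).

Our first result is the following.

\begin{Thm}\label{thm:main}
Let $X\subset\R^n$ be a compact arc-symmetric set and let $A_1,\dots,A_r$ be arc-symmetric subsets of $X$. Then there exist a real algebraic set $X'$ and a semialgebraic homeomorphism $h:X\to X'$ such that:
\begin{itemize}
\item[$(\mathrm{i})$] $h$ and $h^{-1}$ are arc-analytic;
\item[$(\mathrm{ii})$] $h(A_1),\dots,h(A_r)$ are real algebraic sets.
\end{itemize}
\end{Thm}

In particular, the main theorem of \cite{GT} holds without its cobordism hypothesis. By the equivalences proved in that paper, Conjecture~2.8 of \cite{GT} follows as a special case. Theorem~\ref{thm:main} also has consequences for noncompact sets.

\begin{Cor}\label{cor:sphere}
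If $A\subset X$ are compact arc-symmetric sets, then $X\setminus A$ has an algebraic structure. If $M$ is any Nash set or arc-symmetric set, then $M\times S^k$ has an algebraic structure for every $k\geq0$. In particular, so does $M\sqcup M$.
\end{Cor}

Indeed, a difference of real algebraic sets is biregularly isomorphic to a real algebraic set. For the second assertion we may assume that $M$ is closed in $\R^n$. For large $R$, it is semialgebraically homeomorphic to $M\cap\{\|x\|<R\}$. We then take $X=\{(x,y)\in M\times\R^{k+1} \mid \|x\|^2+\|y\|^2=R^2\}$ and $A=X\cap\{y=0\}$.

Our second result shows that one cannot pass from $M\sqcup M$ to $M$.

\begin{Thm}\label{thm:counter}
There is a real algebraic set of dimension four with two connected components, neither of which is homeomorphic to a real algebraic set. In particular, there is a connected Nash set of dimension four without algebraic structure.
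\end{Thm}

The homeomorphisms excluded here are arbitrary, not only semialgebraic. By (K2), the dimension cannot be lowered. The example and its one-point compactification satisfy all the McCrory--Parusi\'nski conditions (see \cite[Remark~4.2]{MP3}), so a different obstruction is needed.

Let us describe the proofs and the origin of the ideas they use.

The outline of the proof of Theorem~\ref{thm:main} is that of Akbulut and King: resolve, approximate one stratum at a time, and blow down. As explained in \cite[Section~1]{GT}, approximating the gluing maps of an arbitrary tower may change the topology of the glued space. There are also bordism obstructions to the approximation. We deal with both difficulties by embedding $X$ with a family of polynomials closed under differentiation, as in Thom's lemma (see \cite[Chapter~9]{BCR}). A version of that lemma for valued fields shows that the strata are sch\"on in the sense of Tevelev \cite{Te}. Their closures in suitable toric varieties form a tower in which small perturbations can be absorbed by the torus action. The tangent bundles in this tower come from the toric varieties, and this makes the bordism obstructions vanish.

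For Theorem~\ref{thm:counter}, we attach singular sheets to an open disc so that the local topology records the signs of the five affine functions defining a regular pentagon. The theory of algebraically constructible functions \cite{MP1,PS} shows that, in any algebraic model, these signs are again signs of polynomials. A parity count on a resolution at infinity gives a contradiction. The same arrangement of five chords is one of the diagrams that Ghys and Simon \cite{GhS} exclude for germs of analytic curves in the plane.

In Theorem~\ref{thm:main} we do not control the ambient space of $X'$, and we leave the following open.

\begin{Que}
Is every compact arc-symmetric subset of $\R^n$ carried onto a real algebraic set by a homeomorphism of $\R^n$?
\end{Que}


\section{Proofs of the results}

This section has four subsections. The first constructs the tower, and the second contains the approximation lemmas. Theorem~\ref{thm:main} is proved in the third. The fourth, which is independent of the others, proves Theorem~\ref{thm:counter}.


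\subsection{Toric compactification of the strata}

Let $X,A_1,\dots,A_r$ be as in Theorem~\ref{thm:main}, and write $\partial_k=\partial/\partial x_k$. After a linear change of coordinates, there is a finite set $\mc P=\mc P_1\sqcup\dots\sqcup\mc P_n$ of polynomials with the following properties.
\begin{itemize}
\item[(P1)] $\mc P_k$ is a nonempty subset of $\R[x_1,\dots,x_k]$ whose members are monic of positive degree in $x_k$. If $P\in\mc P_k$ has degree $m\geq2$ in $x_k$, then $m^{-1}\partial_kP\in\mc P_k$.
\item[(P2)] Let $F_k$ be the product of the members of $\mc P_k$. Each principal subresultant coefficient of $F_k$ and $\partial_kF_k$ with respect to $x_k$ is a constant or a constant multiple of a member of $\mc P_{k-1}$.
\item[(P3)] $X$ and the $A_i$ are unions of sets defined by sign conditions on $\mc P_n$.
\end{itemize}
One constructs $\mc P_n,\mc P_{n-1},\dots$ in this order. At stage $k$, a generic linear change of $x_1,\dots,x_k$ makes the required polynomials monic up to constant factors, and it does not affect the properties already obtained.

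Each $\mc P_k$ contains a polynomial of degree one in $x_k$. Hence $x\mapsto(P(x))_{P\in\mc P}$ is a closed embedding, by which we identify $\C^n$ with a subvariety of $\C^{\mc P}$. For $I\subset\mc P$, let $\T_I=(\C^*)^I$ be the set of points of $\C^{\mc P}$ whose nonzero coordinates are exactly those indexed by $I$. Put $U_I=\C^n\cap\T_I$, with its reduced structure.

We say that $k$ is \emph{free} for $I$ if $\mc P_k\subset I$, and we denote by $d(I)$ the number of free indices. Polynomials in $\mc P_k$, and the coordinates they index, have \emph{level} $k$. For a subspace $L$ of $\C^I$ or $\R^I$, let $L^k$ consist of the vectors of $L$ whose coordinates of level less than $k$ vanish. We call $L$ \emph{triangular} if $\dim L^k/L^{k+1}$ is $1$ for free $k$ and $0$ for the other $k$.

Let $K=\bigcup_m\C((t^{1/m}))$, with its $t$-adic absolute value. Put $\m=\{a\in K \mid |a|<1\}$ and $\mc R=\C[[t]]$. For $x,x'\in K^k$, write $x\sim x'$ if $P(x')\in P(x)(1+\m)$ for every $P$ of level at most $k$.

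\begin{Lem}\label{lem:thom}
Let $b\in K^{k-1}$.
\begin{itemize}
\item[$(\mathrm{i})$] If a closed ball of $K$ with radius in $|K^*|$ contains a root of $F_k(b,\cdot)$, then for some $Q\in\mc P_k$ it contains exactly one root of $Q(b,\cdot)$, counted with multiplicity.
\item[$(\mathrm{ii})$] If $y\neq y'$ and $(b,y)\sim(b,y')$, then $F_k(b,\cdot)$ has no root $\theta$ with $|\theta-y|\leq|y'-y|$.
\end{itemize}
\end{Lem}
\begin{proof}
If a polynomial has $m\geq1$ roots in the ball, its derivative has $m-1$. To see this, rescale to the unit ball, normalize the polynomial and reduce modulo $\m$. The reduction has degree $m$, and the residue field has characteristic zero. By (P1), any $Q\in\mc P_k$ of least degree among those with a root in the ball satisfies (i).

Suppose that (ii) fails. Apply (i) to the ball with center $y$ and radius $|y'-y|$, and let $\theta$ be the root of $Q(b,\cdot)$ in it. The values $Q(b,y)$ and $Q(b,y')$ cannot both vanish, so their quotient lies in $1+\m$. Each root outside the ball contributes a factor in $1+\m$ to this quotient. Hence $(y'-\theta)/(y-\theta)\in1+\m$, that is, $|y'-y|<|y-\theta|$. This is a contradiction.
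\end{proof}

\begin{Lem}\label{lem:arc}
Let $x\in U_I(\C((t)))$ and let $\mc U$ be the closure of the translate $x^{-1}U_I$ in $\T_I\times\operatorname{Spec}\mc R$. After substituting a suitable power of $t$ for $t$ in $x$, the special fiber of $\mc U$ is smooth of dimension $d(I)$ at the identity, and its tangent space there is triangular.
\end{Lem}
\begin{proof}
\textit{Step I.} Take a variable $s_l$ for each free index $l$. By induction on $k$ we construct $\xi=(\xi_1,\dots,\xi_k)$, where $\xi_j\in\mc R[[s]][1/t]$ involves only the $s_l$ with $l\leq j$, such that:
\begin{itemize}
\item[(a)] $\xi(0)=(x_1,\dots,x_k)$, and $P(\xi)=P(x)\varepsilon_P$ with $\varepsilon_P\in1+(s)\mc R[[s]]$ for every $P$ of level at most $k$;
\item[(b)] every $x'\sim(x_1,\dots,x_k)$ equals $\xi(s')$ for some $s'$ with entries in $\m$;
\item[(c)] for each free $l\leq k$ there is $Q\in\mc P_l$ such that $(\partial\varepsilon_Q/\partial s_l)(0)$ is a unit of $\mc R$.
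\end{itemize}
Note that (a) gives $\xi(s')\sim(x_1,\dots,x_k)$ for every $s'$ with entries in $\m$.

Suppose that $\xi=(\xi_1,\dots,\xi_{k-1})$ has been constructed. Let $\mc A=\mc R[[s]][1/t]$, in the variables $s_l$ with $l<k$. This is a normal domain, and its units are the products of a power of $t$ and a unit of $\mc R[[s]]$. By (a) and (P2), each principal subresultant coefficient of $F_k(\xi,\cdot)$ and its derivative is zero or a unit. So the number of distinct roots of $F_k(\xi,\cdot)$ is the same at all points of $\operatorname{Spec}\mc A$. Its monic squarefree part therefore has coefficients in $\mc A$ and unit discriminant. We apply the Abhyankar--Jung theorem \cite{PR}, after multiplying the unknown by a power of $t$. It shows that, after substituting a power of $t$ for $t$, the distinct roots $\theta_j$ all lie in $\mc A$. Their differences are units, so
\begin{equation}\label{eq:diff}
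\theta_i-\theta_j\in(\theta_i(0)-\theta_j(0))\big(1+(s)\mc R[[s]]\big).
\end{equation}
For $P\in\mc P_k$, the polynomial $P(\xi,y)$ is a product of factors $y-\theta_j$.

If $k$ is not free, then $x_k=\theta_i(0)$ for one $i$, and we put $\xi_k=\theta_i$. Property (a) follows from \eqref{eq:diff}, and (b) follows from Lemma~\ref{lem:thom}(ii).

If $k$ is free, apply Lemma~\ref{lem:thom}(i) to the smallest closed ball centered at $x_k$ that contains some $\theta_j(0)$. We obtain $Q\in\mc P_k$ with a single root $\theta_i(0)$ in that ball. Put
\[
\xi_k=\theta_i+(x_k-\theta_i(0))(1+s_k),\qquad c_j=\frac{x_k-\theta_i(0)}{x_k-\theta_j(0)}\in\mc R .
\]
Since $|\theta_i(0)-\theta_j(0)|\leq|x_k-\theta_j(0)|$, formula \eqref{eq:diff} gives
\[
\frac{\xi_k-\theta_j}{x_k-\theta_j(0)}\in1+c_js_k+(s_l:l<k)\,\mc R[[s]].
\]
This proves (a). It also proves (c), because $c_i=1$ and $|c_j|<1$ for the other roots of $Q$. Let $x'$ be as in (b). By induction its first $k-1$ coordinates are $\xi(s')$. Lemma~\ref{lem:thom}(ii), with $y=\xi_k(s',0)$ and $y'=x'_k$, gives $|y'-y|<|y-\theta_i(s')|=|x_k-\theta_i(0)|$. Hence $x'_k=\xi_k(s',s'_k)$ for some $s'_k\in\m$.

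\textit{Step II.} Let $\widehat{\mc O}$ be the completed local ring of $\T_I\times\operatorname{Spec}\mc R$ at the identity of the special fiber, and let $\mathfrak a\subset\widehat{\mc O}$ be the ideal of $\mc U$. The series $(\varepsilon_P)_{P\in I}$ define a homomorphism $\Phi:\widehat{\mc O}\to\mc R[[s]]$ that vanishes on $\mathfrak a$. By (c), the vectors $(\partial\varepsilon_P/\partial s_l)_{P\in I}$, evaluated at $t=0$, $s=0$, form a basis of a triangular subspace. In particular, $\Phi$ is surjective.

The ring $\widehat{\mc O}/\mathfrak a$ has no $t$-torsion, and it is reduced because $\mc U$ is reduced and excellent. The ring $(\widehat{\mc O}/\mathfrak a)[1/t]$ is Jacobson. Each of its closed points is given by a point $x^{-1}x'$ with $x'\in U_I(K)$ and $x'\sim x$. By (b), every element of $\ker\Phi$ vanishes at all these points. Hence $\ker\Phi=\mathfrak a$ and $\widehat{\mc O}/\mathfrak a\cong\mc R[[s]]$.
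\end{proof}

By induction on $|I|$, we choose nonsingular projective toric compactifications $Y_I$ of $\T_I$, with fans $\Sigma_I$ in $\R^I$, such that:
\begin{itemize}
\item[(F1)] each cone lies on one side of each hyperplane $w_P=0$ and $w_P=w_Q$;
\item[(F2)] for $J\subset I$, the coordinate projection $\pr_J:\T_I\to\T_J$ extends to a morphism $\pi_{IJ}:Y_I\to Y_J$;
\item[(F3)] the closure $\mc W$ of $\{(g,g')\in\T_I^2 \mid gg'\in U_I\}$ in $Y_I\times\T_I$ is flat over $Y_I$;
\item[(F4)] for each free $k$, the map $[\partial_kP/P]_{P\in\mc P_k}:U_I\to\PP(\C^{\mc P_k})$ extends to a morphism on $Y_I$ defined over $\R$.
\end{itemize}
This is possible because each condition holds for all refinements of some complete fan. For (F4), note that $\partial_kP/P$ is a constant times a Laurent monomial in the coordinates of $\T_I$, by (P1). For (F3) we use the construction of \cite[Section~2]{Te}. Let $U'$ be the closure of $U_I$ in $(\PP^1)^I$. The orbit map $g\mapsto[g^{-1}U']$ to the Hilbert scheme extends to $Y_I$ when the fan is fine enough. Then $\mc W$ is an open subscheme of the pull-back of the universal family.

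We write $v\cdot y$ for the tangent vector at $y\in Y_I$ defined by an element $v$ of the Lie algebra $\C^I$ of $\T_I$.

\begin{Lem}\label{lem:schon}
The closure $\overline U_I$ of $U_I$ in $Y_I$ is nonsingular of dimension $d(I)$ and transverse to all the orbits. For each $y\in\overline U_I$, the space $L_y=\{v \mid v\cdot y\in T_y\overline U_I\}$ is triangular.
\end{Lem}
\begin{proof}
Choose $x\in U_I(\C((t)))$ with limit $y$. By (F3), the pull-back of $\mc W$ along this arc is the scheme $\mc U$ of Lemma~\ref{lem:arc}. So the flat morphism $\mc W\to Y_I$ is smooth at $(y,1)$, and its fiber has a triangular tangent space there. The automorphism $(y,g)\mapsto(gy,g)$ of $Y_I\times\T_I$ carries $\mc W$ onto $\overline U_I\times\T_I$, and it turns the morphism into $(y,g)\mapsto g^{-1}y$. The assertions follow.
\end{proof}

From now on, $\T_I$, $U_I$, $\overline U_I$, $Y_I$ and $L_y$ denote the sets of real points. We write $O_\sigma\subset Y_I$ for the closure of the orbit of a cone $\sigma\in\Sigma_I$, and $G_I=(\R_{>0})^I\subset\T_I$. For $J\subset I$ we identify $G_I$ with $G_J\times G_{I\setminus J}$.

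Let $V_I$ be the closure of $X\cap\T_I$ in $Y_I$. By (F1) and the compactness of $X$, the inclusion of $X\cap\T_I$ extends to a Nash map $p_I:V_I\to X$.

The set $V_I$ is a union of connected components of $\overline U_I$. To see this, take $y\in V_I$ and local coordinates on $\overline U_I$ at $y$ in which $U_I$ is the complement of some coordinate hyperplanes. By (P3), each of the resulting orthants is contained in $X$ or disjoint from it, and at least one is contained in $X$. Two adjacent orthants are joined by a segment, whose image in $\R^n$ is an analytic arc. Since $X$ is arc-symmetric, all the orthants lie in $X$. For the same reason, the closure of $A_i\cap\T_I$ is a union of connected components of $V_I$.

A \emph{face} of $V_I$ with cone $\sigma$ is a connected component $S$ of $V_I\cap O_\sigma$, where $\sigma=0$ is allowed. It is a closed Nash manifold. The union $\partial S$ of the smaller faces contained in $S$ is a divisor with normal crossings. We also put $\partial V_I=V_I\setminus\T_I$.

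Since $X$ is bounded, the cone $\sigma$ of a face lies in $(\R_{\geq0})^I$. For a ray $\rho$ of $\sigma$, let $J(\rho)\subsetneq I$ be the set of coordinates that vanish on $\rho$. By (F1), the sets $J(\rho)$ attached to the rays of $\sigma$ are totally ordered by inclusion.

\begin{Lem}\label{lem:faces}
Let $S$ be a face of $V_I$ with cone $\sigma$.
\begin{itemize}
\item[$(\mathrm{i})$] $TS$ is stably isomorphic to the restriction of an algebraic vector bundle on $O_\sigma$.
\end{itemize}
Moreover, let $\rho$ be a ray of $\sigma$, and put $J=J(\rho)$ and $\pi=\pi_{IJ}$. Then:
\begin{itemize}
\item[$(\mathrm{ii})$] $\pi(S)$ lies in a face of $V_J$ of dimension at most $\dim S$, and $p_I=p_J\circ\pi$ on $S$.
\item[$(\mathrm{iii})$] The multiplication map $G_{I\setminus J}\times S\to O_\sigma\cap\pi^{-1}(V_J)$ is a submersion of Nash manifolds.
\end{itemize}
\end{Lem}
\begin{proof}
(i) The spaces $L_y^k$ have constant dimension, so they form a filtration of a vector bundle $L$ on $V_I$. At a point of $X\cap\T_I$, a vector of $L^k$ corresponds to a tangent vector with $dx_1=\dots=dx_{k-1}=0$. For free $k$, its coordinates of level $k$ are thus proportional to $(\partial_kP/P)_{P\in\mc P_k}$. By continuity, $L^k/L^{k+1}$ is the pull-back of the tautological line bundle under the morphism in (F4). Hence $L$ is isomorphic to the restriction of an algebraic vector bundle on $Y_I$. By transversality, the normal bundle of $S$ in $O_\sigma$ is $\R^I/L$. Therefore $TS\oplus\R^I\cong(TO_\sigma\oplus L)|_S$.

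(ii) The points of $V_I\cap O_\rho$ in the open orbit of $O_\rho$ are dense in $V_I\cap O_\rho$. At such a point $y$ we have $p_I(y)=\pi(y)\in X\cap\T_J$. So $\pi(V_I\cap O_\rho)\subset V_J$, and $p_I=p_J\circ\pi$ on $V_I\cap O_\rho$. We claim that
\begin{equation}\label{eq:log}
\pr_J(L_y)=L_{\pi(y)}\quad\text{for every }y\in V_I\cap O_\rho .
\end{equation}
If $v\in L_y$, then $v\cdot y$ is tangent to $V_I\cap O_\rho$, and so $\pr_Jv\in L_{\pi(y)}$. Each index $k$ that is free for $J$ is free for $I$, and $\pr_J$ keeps all the coordinates of level $k$. Choosing a vector in $L_y^k\setminus L_y^{k+1}$ for each such $k$, we obtain $d(J)$ vectors with independent projections. This proves \eqref{eq:log}.

Let $O_\tau\subset Y_J$ be the smallest orbit closure containing $\pi(O_\sigma)$. If $y\in S\setminus\partial S$, then $\pi(y)$ lies in the open orbit of $O_\tau$. By \eqref{eq:log}, the tangent space of $V_J\cap O_\tau$ at $\pi(y)$ is $L_{\pi(y)}\cdot\pi(y)=d\pi(T_yS)$. This gives the bound on the dimension.

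(iii) The target is a manifold because $V_J\cap O_\tau$ is transverse to the orbits of $O_\tau$ and $\pi$ maps each orbit submersively to an orbit. By equivariance it is enough to consider points $(1,y)$. By Lemma~\ref{lem:schon}, a tangent vector of the target at $y$ can be written as $\delta+v\cdot y$, with $\delta\in T_yS$ and $v\in\R^I$. Then $\pr_Jv\in L_{\pi(y)}$. By \eqref{eq:log} there is $v'\in L_y$ with $v-v'\in\R^{I\setminus J}$. Since $v'\cdot y\in T_yS$, the given vector is in the image of the differential.
\end{proof}


\subsection{Approximation lemmas}

By an \emph{algebraic manifold} we mean a compact nonsingular real algebraic set. A \emph{regular structure} on a closed Nash manifold is a Nash diffeomorphism onto an algebraic manifold. It allows us to speak of regular maps and algebraic subsets. Homology has coefficients in $\Z/2$, and bordism is unoriented. A homology or bordism class of an algebraic manifold $B$ is \emph{algebraic} if it is represented by a regular map from an algebraic manifold to $B$.

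We use the following standard extension property. The Nash case is contained in \cite[Theorem~1.6]{BFR}.
\begin{itemize}
\item[(E)] Let $D$ be a finite union of nonsingular algebraic hypersurfaces in general position in an algebraic manifold. A function on $D$ that is regular on each hypersurface extends to a regular function on the manifold. The same holds for Nash hypersurfaces and Nash functions on a closed Nash manifold.
\end{itemize}

The three lemmas below are variants of arguments from the proof of the Nash--Tognoli theorem (compare \cite[Sections II.7 and II.8]{AK}).

\begin{Lem}\label{lem:bordism}
Let $f:S\to B$ be a smooth map from a closed manifold to an algebraic manifold. Suppose that $f_*(w\cap[S])$ is algebraic for every monomial $w$ in the Stiefel--Whitney classes of $S$, including $w=1$. Then the bordism class of $f$ is algebraic.
\end{Lem}
\begin{proof}
Choose regular maps $f_i$ representing a basis of the algebraic part of $H_*(B)$, and smooth maps $g_j$ representing a basis of a graded complement. By \cite[Section~17]{CF}, we have $[f]=\sum a_i[f_i]+\sum b_j[g_j]$, with coefficients in the bordism ring of a point. The first sum is algebraic by the Nash--Tognoli theorem. Regular maps satisfy the hypothesis of the lemma, because Stiefel--Whitney classes of algebraic manifolds are algebraic \cite[Chapters 11 and 12]{BCR}. So the second sum satisfies it too.

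Suppose that some $b_j$ is nonzero. Let $m$ be the least dimension of such a $b_j$, and choose a monomial $w$ of degree $m$ that does not vanish on one of them. The homology class associated with $w$ and the second sum is a nontrivial combination of the classes represented by the $g_j$. It is not algebraic, which is a contradiction.
\end{proof}

\begin{Lem}\label{lem:component}
Let $B$ be an algebraic manifold and let $S\subset B\times\R^N$ be a compact smooth submanifold without boundary. Suppose that $TS$ is stably isomorphic to the pull-back of an algebraic vector bundle $\xi$ on $B$. Let $D\subset S$ be a finite union of nonsingular algebraic subsets of $B\times\R^N$. Assume that $D$ is nonsingular or that $S$ is a Nash submanifold.

Then there are an algebraic manifold $\widehat S\subset B\times\R^N\times\R^{N'}$ and a diffeomorphism from $S$ onto a union of connected components of $\widehat S$, arbitrarily $C^\infty$-close to the inclusion and equal to it on $D$. If $S$ is Nash, the diffeomorphism can be taken to be Nash.
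\end{Lem}
\begin{proof}
Choose an algebraic subbundle $\eta\subset B\times\R^{N'}$ of large rank such that $TB\oplus\eta$ is stably isomorphic to $\xi$. Let $\Omega$ be the product of its total space with $\R^N$. The normal bundle of $S$ in $\Omega$ is stably trivial and of large rank $c$, so it is trivial. Hence $S$ is the zero set of a submersion $\varphi$ from a neighborhood of $S$ to $\R^c$. We take $\varphi$ to be Nash if $S$ is Nash.

Let $g_1,\dots,g_l$ be polynomials generating the ideal of $D$. Near each point, the components of $\varphi$ are combinations of the $g_j$ with smooth coefficients. This is clear if $D$ is nonsingular. In the Nash case, it holds with analytic coefficients for each nonsingular piece of $D$. It then holds for $D$, because extension of ideals to the analytic local ring commutes with finite intersections, by flatness.

Keeping $\varphi$ unchanged near $S$, extend it to $\Omega$ so that $0$ is a regular value and the first component equals $1$ outside a ball of radius $R_1$. By a partition of unity, $\varphi=\sum g_j\alpha_j$ with smooth maps $\alpha_j$. Fix $R_1<R_2<R_3$. Replace the $\alpha_j$ by polynomial maps close to them on the ball of radius $R_3$. Then add $(\sum g_j^2)(\|x\|/R_2)^{2m}$ to the first component. For large $m$, the new map is close to $\varphi$ on the ball of radius $R_1$. Its first component is positive outside that ball, by the \L ojasiewicz inequality at infinity. Let $\widehat S$ be its zero set, which contains $D$. The required diffeomorphism is the inverse of a tubular retraction onto $S$, restricted to the part of $\widehat S$ near $S$.
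\end{proof}

\begin{Lem}\label{lem:remove}
Let $F:\widehat S\to B$ be a regular map of algebraic manifolds and let $S$ be a union of connected components of $\widehat S$. Suppose that the bordism class of $F|_S$ is algebraic. Then there exist:
\begin{itemize}
\item an algebraic manifold $W$ containing $\widehat S$ as a hypersurface, and a regular extension $F:W\to B$;
\item an algebraic line bundle on $W$, with a regular section $s_0$ and a smooth section $s_1$, both transverse to the zero section,
\end{itemize}
such that $s_0$ generates the ideal of $\widehat S$ at each point of $\widehat S$, the zero set of $s_1$ is $S$, and $s_1=s_0$ near $S$.
\end{Lem}
\begin{proof}
The bordism class of $F$ on $\Gamma=\widehat S\setminus S$ is also algebraic. So there are an algebraic manifold $Q$ and a compact manifold $C$ with boundary $\Gamma\sqcup Q$, together with a map $C\to B$ that equals $F$ on $\Gamma$ and is regular on $Q$. Let $W_0$ be the disjoint union of $S\times S^1$ and the double of $C$. It contains $H=\widehat S\sqcup Q$ as a two-sided hypersurface, and the regular map $H\to B$ extends smoothly to $W_0$. The stable tangent bundle of $W_0$ is classified by a map to a Grassmannian $\mathbb G$. By homotopy extension we may assume that this map is regular on $H$. Finally, extend the algebraic embedding of $H$ to a smooth embedding of $W_0$ in some $\R^N$.

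Apply Lemma~\ref{lem:component} to $W_0\subset(B\times\mathbb G)\times\R^N$, with $D=H$. This gives $W$ and $F$, and we identify $W_0$ with a union of components of $W$. Take the line bundle of the divisor $H$, with its canonical section $s_0$. This bundle is topologically trivial on the double of $C$, where $\partial C$ bounds. Let $s_1$ be a nowhere zero section on the double of $C$, and let $s_1=s_0$ on the other components of $W$.
\end{proof}


\subsection{Proof of Theorem \ref{thm:main}}

We now make the tower algebraic. The Nash manifolds $V_I$ and the gluing maps are kept fixed. We only move the embeddings $V_I\subset Y_I$, by the torus action.

\begin{Lem}\label{lem:tower}
There exist regular structures on the $V_I$ and Nash maps $u_I:V_I\to G_I$ such that:
\begin{itemize}
\item[$(\mathrm{i})$] every face of $V_I$ is a nonsingular algebraic subset;
\item[$(\mathrm{ii})$] the map $z_I:V_I\to Y_I$ given by $z_I(y)=u_I(y)y$ is regular;
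\item[$(\mathrm{iii})$] if $\rho$ is a ray with $V_I\cap O_\rho\neq\emptyset$ and $J=J(\rho)$, then $\pi_{IJ}:V_I\cap O_\rho\to V_J$ is regular, and $\pr_J\circ u_I=u_J\circ\pi_{IJ}$ on $V_I\cap O_\rho$.
\end{itemize}
\end{Lem}
\begin{proof}
We use induction on $|I|$ and, for fixed $I$, on the dimension of the faces. Let $S$ be a face of $V_I$ with cone $\sigma$. Suppose that the regular structures and the map $u_I$ have been defined on all faces of smaller dimension, compatibly with inclusions and with (i)--(iii). We extend them over $S$ in five steps.

\textit{Step I: the target.} If $\sigma\neq0$, let $J$ be the largest of the sets $J(\rho)$ attached to the rays of $\sigma$. If $\sigma=0$, put $J=\emptyset$ and read $V_J$ as the point $Y_\emptyset$. In that case, the dimension bound in Lemma~\ref{lem:faces}(ii) is trivial, and Lemma~\ref{lem:faces}(iii) holds by transversality. Write $\pi=\pi_{IJ}$.

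It is enough to obtain (iii) on $S$ for this $J$. Indeed, if $\rho$ is not a ray of $\sigma$, then $S\cap O_\rho\subset\partial S$. Now let $\rho$ be a ray of $\sigma$ with $J'=J(\rho)\subsetneq J$. Let $\tau'$ be the smallest cone of $\Sigma_J$ containing $\pr_J(\rho)$, so that $\pi(S)\subset V_J\cap O_{\tau'}$. The sets attached to the rays of $\tau'$ are nested and have intersection $J'$, so one of them equals $J'$. Thus (iii) for $J'$ follows from (iii) for $J$ and the induction hypothesis on $V_J$.

Let $O_\tau$ be the smallest orbit closure containing $\pi(O_\sigma)$. Put
\[
E=V_J\cap O_\tau,\qquad B=E\times O_\sigma,\qquad \Theta=\{(b,z)\in B \mid z_J(b)=\pi(z)\},
\]
where $E$ has the regular structure already constructed. In toric charts, multiplication by $u_J$ multiplies the coordinates by positive functions. So $z_J:E\to O_\tau$ is transverse to the orbits, and $\Theta$ is an algebraic manifold.

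Extend $u_I$ from $\partial S$ to a Nash map $u:S\to G_I$ with $\pr_J\circ u=u_J\circ\pi$. This formula prescribes the coordinates in $J$, consistently with (iii) on $\partial S$. The other coordinates are extended by (E), and then made positive by adding a large multiple of a nonnegative Nash function with zero set $\partial S$. Define
\[
\nu:G_{I\setminus J}\times S\to\Theta,\quad \nu(g,y)=\big(\pi(y),g\,u(y)y\big),\qquad f=\nu(1,\cdot):S\to\Theta .
\]
The map $f$ is regular on every face in $\partial S$. The map $(b,z)\mapsto u_J(b)^{-1}z$ is a Nash diffeomorphism from $\Theta$ onto $O_\sigma\cap\pi^{-1}(V_J)$. It turns $\nu$ into the multiplication map of Lemma~\ref{lem:faces}(iii), up to a diffeomorphism of the source. Hence $\nu$ is a submersion.

\textit{Step II: reduction to an approximation.} It is enough to prove the following.
\begin{itemize}
\item[$(*)$] There are an algebraic manifold $S'$, a Nash diffeomorphism $\psi:S\to S'$ and a regular map $F':S'\to\Theta$ with these properties: $\psi$ maps each face in $\partial S$ biregularly onto an algebraic subset, and $F'\circ\psi$ is arbitrarily $C^1$-close to $f$ and equal to $f$ on $\partial S$.
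\end{itemize}
Indeed, choose a Nash complement to $\ker d\nu$ along $\{1\}\times S$. Using this complement, a Nash tubular neighborhood and the inverse function theorem, we lift $F'\circ\psi$ through $\nu$. The lift is a Nash map $(g,\varphi):S\to G_{I\setminus J}\times S$ that is $C^1$-close to $(1,\mathrm{id})$ and equal to it on $\partial S$. In particular, $\varphi$ is a Nash diffeomorphism. Give $S$ the regular structure $\psi\circ\varphi^{-1}$, and put $u_I=(g\circ\varphi^{-1})u$ on $S$. Then $(\pi,z_I)=F'\circ\psi\circ\varphi^{-1}$ is regular and $\pr_J\circ u_I=u_J\circ\pi$. The data on $\partial S$ are unchanged.

\textit{Step III: the bordism class of $f:S\to B$ is algebraic.} The homology of the real toric manifold $O_\sigma$ has a basis $(o_j)$ consisting of classes of orbit closures \cite{DJ}. The face $S$ is transverse to these. By Poincar\'e duality, for every $c\in H^*(O_\sigma)$ the class $c|_S\cap[S]$ is a sum of fundamental classes of faces $S_1\subset S$. By Lemma~\ref{lem:faces}(ii), each $\pi_*[S_1]$ is zero or the class of a face contained in $E$. So $\pi_*(c|_S\cap[S])$ is algebraic in $E$.

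Let $(c_j)$ be the basis of $H^*(O_\sigma)$ dual to $(o_j)$. The second component of $f$ is homotopic to the inclusion, because $G_I$ is contractible. The K\"unneth formula gives
\[
f_*(c|_S\cap[S])=\sum_j\pi_*\big((cc_j)|_S\cap[S]\big)\times o_j ,
\]
and this class is algebraic. By Lemma~\ref{lem:faces}(i), every monomial in the Stiefel--Whitney classes of $S$ has the form $c|_S$. Lemma~\ref{lem:bordism} now applies.

\textit{Step IV: an approximation with extra components.} For each cone $\sigma_1\supsetneq\sigma$, take the coordinates of an algebraic embedding of the disjoint union of faces $S\cap O_{\sigma_1}$. By (E), extend them to regular functions on the remaining faces in $\partial S$, in order of increasing dimension, and then to Nash functions on $S$. Add to this list a Nash function with zero set $\partial S$, and its products with the coordinates of a Nash embedding of $S$. We obtain a Nash map $e:S\to\R^N$.

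The map $(f,e):S\to\Theta\times\R^N$ is an embedding. This is clear off $\partial S$. On $\partial S$, use that the second component of $f$ preserves the orbits and is transverse to them, and that $e$ embeds each $S\cap O_{\sigma_1}$. Moreover, $(f,e)$ is a biregular embedding on every face in $\partial S$.

By Lemma~\ref{lem:faces}(i), we can apply Lemma~\ref{lem:component} with $D=\partial S$. It identifies $S$ with a component of an algebraic manifold $\widehat S$, in which the faces in $\partial S$ are algebraic subsets with their given structures. The projection $F:\widehat S\to\Theta$ is regular, close to $f$ on $S$ and equal to $f$ on $\partial S$.

\textit{Step V: removal of the extra components.} Regard $F$ as a map to $B$. By Step III, Lemma~\ref{lem:remove} gives $W$, $s_0$, $s_1$ and an extension $F=(\beta,\zeta):W\to E\times O_\sigma$. Let $q$ be a regular function on $W$ with zero set $\partial S$. Let $m\geq1$ exceed the degrees of all the monomials that express $\pi:O_\sigma\to O_\tau$ in the standard toric charts.

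The section $(s_1-s_0)/q^m$ is smooth and vanishes near $S$. Approximate it by a regular section $s$, and put
\[
S'=\{s_0+q^ms=0\}.
\]
This algebraic manifold contains $\partial S$ and is $C^\infty$-close to $S$. A Nash tubular retraction gives a Nash diffeomorphism $\psi:S\to S'$ that is close to the inclusion and fixes $\partial S$. It remains to correct $F|_{S'}$ so that it takes values in $\Theta$.

The map $\zeta\circ\psi$ is close to the second component of $f$ and agrees with it on $\partial S$. Hence $\zeta|_{S'}$ is transverse to the orbits, and the preimage of each toric divisor is the corresponding union of faces. Thus, locally on $S'$, each chart coordinate of $\zeta$ is a unit or an equation of a face, and so it divides $q$.

The regular maps $\alpha=z_J\circ\beta$ and $\alpha'=\pi\circ\zeta$ from $W$ to $O_\tau$ agree on $\widehat S$. Cover $S$ by finitely many Zariski open sets on which $\zeta$ takes values in a toric chart, $\alpha$ and $\alpha'$ take values in a corresponding chart of $O_\tau$, and the differences $\alpha_j-\alpha'_j$ of their coordinates are multiples of $s_0$. On $S'$, these differences are the same multiples of $-q^ms$. Each $\alpha'_j$ is a product of fewer than $m$ chart coordinates of $\zeta$. Therefore $q^m/\alpha'_j$ is regular on the part of $S'$ considered, and it vanishes on $\partial S$. By transversality, it stays locally $C^1$-bounded as $S'$ tends to $S$. On the other hand, $s$ tends to zero near $S$.

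It follows that the quotients $\alpha_j/\alpha'_j$ are regular, $C^1$-close to $1$ and equal to $1$ on $\partial S$. They define a regular map $\omega$ from $S'$ to the torus of $O_\tau$, with $\alpha=\omega\alpha'$. The local definitions agree because they agree on the dense set $S'\setminus\partial S$. The torus of $O_\tau$ is a quotient of $\T_I$ by a subtorus, so the quotient map has a homomorphic section $\lambda$. The regular map $F'=(\beta,\lambda(\omega)\zeta)$ sends $S'$ into $\Theta$ and satisfies $(*)$.
\end{proof}

We finish with the algebraic blowing down of \cite[Section II.6]{AK}, keeping track of the subsets $A_i$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
List the subsets $I_1,I_2,\dots$ of $\mc P$ by nondecreasing cardinality. The sets $X_j=X\cap(\T_{I_1}\cup\dots\cup\T_{I_j})$ are compact. Starting from $X_0=\emptyset$, we construct homeomorphisms $h_j$ from $X_j$ onto real algebraic sets $X'_j$ such that:
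\begin{itemize}
\item[(a)] for $I\in\{I_1,\dots,I_j\}$, the map $h_j\circ p_I$ is regular on $V_I$, and its restriction to $V_I\setminus\partial V_I$ has a regular inverse;
\item[(b)] the sets $h_j(X_i)$, $i\leq j$, and $h_j(A_i\cap X_j)$, $i\leq r$, are algebraic.
\end{itemize}

Suppose that $h_j$ is given, with $X'_j\subset\R^N$. Put $I=I_{j+1}$ and $V=V_I$. By Lemma~\ref{lem:faces}(ii), Lemma~\ref{lem:tower}(iii) and (a), the map $h_j\circ p_I$ is regular on each hypersurface $V\cap O_\rho$. By (E), it extends from $\partial V$ to a regular map $\theta_0:V\to\R^N$. Let $q$ be a regular function on $V$ with zero set $\partial V$. Let $g_i\geq0$ be a polynomial with zero set $h_j(A_i\cap X_j)$. Define $\gamma_i$ to be $0$ on the components of $V$ that form the closure of $A_i\cap\T_I$, and $g_i\circ\theta_0+q^2$ on the other components. This function is regular by Lemma~\ref{lem:tower}(i). Put
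\[
\theta=(\theta_0,q,\gamma_1,\dots,\gamma_r),\qquad X''=\{(x,0,g_1(x),\dots,g_r(x)) \mid x\in X'_j\}.
\]
Then $X''$ is a biregular copy of $X'_j$, and $\theta^{-1}(X'')=\partial V$.

By \cite[Theorem 2.5.13]{AK}, we may assume that $V$ is the zero set of a nonconstant polynomial $P_0(v)$ whose leading form vanishes only at the origin. Write $\theta=\theta_1/\theta_2$, where $\theta_1$ is a polynomial map and $\theta_2$ is a polynomial without zeros on $V$. For large $m$, the polynomial
\[
P(y,v)=P_0(v)^{2m}+\|\theta_2(v)y-\theta_1(v)\|^2
\]
has the same degree $\delta$ and the same leading form in $v$ as $P_0^{2m}$. Let $Q$ be a polynomial with zero set $X''$. The zero set of the polynomial $Q(y)^\delta P(y,x/Q(y))$ is
\[
X'_{j+1}=(X''\times\{0\})\cup\Phi(V),\qquad\text{where }\Phi(v)=\big(\theta(v),Q(\theta(v))\,v\big).
\]
Both $X_{j+1}$ and $X'_{j+1}$ are obtained by attaching $V$ to $X_j$ along $p_I|_{\partial V}$. This gives a homeomorphism $h_{j+1}$ with $h_{j+1}\circ p_I=\Phi$. Off $X''\times\{0\}$, the inverse of $\Phi$ is $(y,x)\mapsto x/Q(y)$, so (a) holds. The coordinate corresponding to $\gamma_i$ has zero set $h_{j+1}(A_i\cap X_{j+1})$ in $X'_{j+1}$, so (b) holds.

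Let $h:X\to X'$ be the last of these homeomorphisms. It is semialgebraic by (a). It remains to check arc-analyticity.

Let $\gamma$ be an analytic arc germ in $X$. For small $t\neq0$, the point $\gamma(t)$ lies in a fixed $\T_I$. Since $Y_I$ is projective, $\gamma$ lifts to an analytic arc in $V_I$. Hence $h\circ\gamma$ is analytic.

Conversely, let $\gamma$ be an analytic arc germ in $X'$. By (b), for small $t\neq0$ it lies in a fixed set $h(X\cap\T_I)$. By (a), it has a meromorphic lift to the algebraic manifold $V_I$. This lift is bounded, so it is analytic. Its composite with the Nash map $p_I$ is $h^{-1}\circ\gamma$.
\end{proof}


\subsection{Proof of Theorem \ref{thm:counter}}

Let $\varphi$ be an integer-valued semialgebraic function on a locally compact semialgebraic set. Its half-link $\hl\varphi(x)$ is one half of the Euler integral of $\varphi$ over the link of $x$. On a real algebraic set, a function is \emph{algebraically constructible} if it is a finite sum of signs of polynomials. We use two known facts.
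\begin{itemize}
\item[(C1)] The algebraically constructible functions form a ring that is stable under $\hl$ (\cite[Theorem 2.5]{MP1} and \cite{PS}).
\item[(C2)] If $h$ is any homeomorphism of such sets, and both $\varphi$ and $\varphi\circ h$ are semialgebraic, then $\hl(\varphi\circ h)=(\hl\varphi)\circ h$ \cite[Appendix, A.7]{MP1}.
\end{itemize}

Let $\varphi$ be algebraically constructible. Partition its domain into Zariski constructible pieces according to which of the polynomials involved vanish. The characteristic functions of the pieces are algebraically constructible. On each piece, $\varphi=\sum_{i=1}^m\operatorname{sgn}g_i$ with nowhere zero polynomials $g_i$. Hence, on that piece,
\[
\varphi\equiv m-1+\operatorname{sgn}(g_1\cdots g_m)\pmod4,\qquad \varphi^2=m+2\sum_{i<j}\operatorname{sgn}(g_ig_j).
\]
This gives the following well-known consequences.
\begin{itemize}
\item[(C3)] The set where $\varphi$ is odd is a union of pieces, and on each of them $(-1)^{(\varphi-1)/2}$ is the sign of a polynomial. If $\varphi$ is even everywhere, then $\varphi^2/2$ is algebraically constructible.
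\end{itemize}

On any real algebraic set, put $\varphi=\hl\mathbf 1$ and let $a$ be the characteristic function of the set where $\varphi$ is odd. Define
\[
\beta_1=a(1-\varphi),\qquad\beta_0=(a-1)\varphi,\qquad\gamma_1=\beta_1^2/2,\qquad\gamma_0=\beta_0^2/2,
\]
and
\[
\psi_1=\hl a-2,\quad\psi_2=\hl\gamma_1,\quad\psi_3=\hl\beta_1\cdot\hl\gamma_1,\quad\psi_4=\hl\gamma_0,\quad\psi_5=\hl\beta_0\cdot\hl\gamma_0 .
\]
The functions $\beta_0$ and $\beta_1$ are even. By (C1) and (C3), the $\psi_i$ are algebraically constructible. They are defined locally. By (C2), they are preserved by every homeomorphism between open semialgebraic subsets of real algebraic sets.

We now construct the example. For $i\in\Z/5$ and $b=(b_1,b_2)\in\R^2$, put
\[
\ell_i(b)=b_1\cos(2\pi i/5)+b_2\sin(2\pi i/5)-1 .
\]
For $\ell\in\{\ell_1,\dots,\ell_5\}$, consider the algebraic sets
\begin{align*}
N_1(\ell)&=\{(b,w_0,w_1) \mid w_1^2=\ell(b)w_0^2\},\\
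N_2(\ell)&=\{(b,v,w_0,w_1) \mid w_1^2=\ell(b)w_0^2\},\\
N_3(\ell)&=\{(b,v,w_0,w_1,w_2) \mid w_1^2=\ell(b)w_0^2,\ w_2^2=vw_0^2\},\\
N_4&=\{(b,v,w_0,w_1) \mid w_1^2=vw_0^2\}.
\end{align*}
Write $w$ for the tuple of the $w_j$. The set $N_1(\ell)$ is a $3$-manifold off the plane $\{w=0\}$. Each of the other sets $N$ is a $4$-manifold off its three-dimensional \emph{axis} $\{w=0\}$. For such an $N$, take one more variable $w'$ and put
\[
N^+=(N\times\{0\})\cup(\{w=0\}\times\R).
\]
Thus $N^+$ has two more half-sheets along the axis than $N$.

Consider the seven sets
\[
N_1(\ell_1),\quad N_2(\ell_2),\quad N_3(\ell_3),\quad N_4,\quad N_2(\ell_4)^+,\quad N_3(\ell_5)^+,\quad N_4^+ .
\]
Let them share the variable $b$, and give each its own copy of the remaining variables. Embed each of them in the space of all the variables by setting the others equal to zero. Any two then meet exactly along the plane $\R^2\times\{0\}$. Let $M_0$ be their union, and define
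\[
M=M_0\cap\{\|b\|<2\},\qquad\Delta=\{\|b\|<2\}\times\{0\}\subset M .
\]
The set $M$ has dimension four. It is connected: one reaches $\Delta$ by shrinking $w$ and $w'$ to zero, and then $v$. The algebraic set $\{(x,s)\in M_0\times\R \mid s^2(4-\|b\|^2)=1\}$ therefore has two connected components, both Nash isomorphic to $M$. We must show that $M$ is not homeomorphic to a real algebraic set.

At a point of $\Delta$ where no $\ell_i$ vanishes, put $x_i=1$ if $\ell_i>0$ and $x_i=0$ if $\ell_i<0$. We call $(x_1,\dots,x_5)\in(\Z/2)^5$ the \emph{type} of the point.

\begin{Lem}\label{lem:signs}
Outside a semialgebraic subset of $M$ of dimension at most one, we have $\psi_i\equiv1+2x_i\pmod4$ on $\Delta$ for $i=1,\dots,5$, and $\psi_3\psi_5$ is even on $M\setminus\Delta$. The congruences hold at every point of $\Delta$ where no $\ell_i$ vanishes.
\end{Lem}
\begin{proof}
Triangulate $M$ compatibly with all the sets and functions involved. The \emph{valence} of a $3$-simplex is the number $\kappa$ of adjacent $4$-simplices. We have $\varphi=0$ on open $4$-simplices and $\varphi=1-\kappa/2$ on open $3$-simplices. So $a,\beta_i,\gamma_i$ vanish on open $4$-simplices, and on open $3$-simplices
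\[
(a,\beta_1,\gamma_1,\beta_0,\gamma_0)=
\begin{cases}
(1,2j,2j^2,0,0)&\text{if }\kappa=4j,\\
(0,0,0,2j,2j^2)&\text{if }\kappa=4j+2.
\end{cases}
\]
Let $\chi$ be one of these five functions. Then $\hl\chi=\chi$ on open simplices of dimension $3$ and $4$. The link of a point in an open $2$-simplex is the join of a circle and a graph. So, at such a point, $\hl\chi$ is half the sum of the values of $\chi$ on the adjacent $3$-simplices. Simplices of valence $2$ contribute nothing.

Take a $2$-simplex in $\Delta$. The set $N_1(\ell_1)$ contains $4x_1$ adjacent $3$-simplices, all of valence $0$. Each of the six axes contains two adjacent $3$-simplices, with the following valences.
\[
\begin{array}{c|cccccc}
&N_2(\ell_2)&N_3(\ell_3)&N_4&N_2(\ell_4)^+&N_3(\ell_5)^+&N_4^+\\ \hline
v>0&4x_2&8x_3&4&2+4x_4&2+8x_5&6\\
v<0&4x_2&0&0&2+4x_4&2&2
\end{array}
\]
All other adjacent $3$-simplices have valence $2$. Hence $\hl a=3+2x_1$ and
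\begin{align*}
\hl\beta_1&=1+2x_2+2x_3,&\hl\gamma_1&=1+2x_2+4x_3,\\
\hl\beta_0&=1+2x_4+2x_5,&\hl\gamma_0&=1+2x_4+4x_5 .
\end{align*}
The congruences follow. Where no $\ell_i$ vanishes, $M$ is locally a product over $\Delta$, as one sees by rescaling the variables $w_1$. So they hold at all such points.

Off $\Delta$, the functions $\hl\beta_i=\beta_i$ are even on simplices of dimension $3$ and $4$. A $2$-simplex not contained in $\Delta$ lies in just one of the seven sets. In the first four, $\beta_0$ vanishes on all $3$-simplices. In the last three, $\beta_1$ does. So $\psi_3\psi_5=0$ on that $2$-simplex.
\end{proof}

Let us describe the types that occur. Write $e_i$ for the standard basis of $(\Z/2)^5$, and $C_x\subset\Delta$ for the set of points of type $x$. Since $2\cos(2\pi/5)<1$, we have
\begin{equation}\label{eq:pent}
\ell_i+\ell_{i+2}<0\quad\text{on }\Delta .
\end{equation}
So only the type $0$ and the ten types in
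\[
\mc T=\{e_i,\ e_i+e_{i+1} \mid i\in\Z/5\}
\]
occur. The closure of $C_0$ is a regular pentagon with circumradius $1/\cos(\pi/5)<2$. It is a compact subset of $\Delta$.

Call an unordered pair of types \emph{marked} if it is one of
\[
\{e_1,\ e_1+e_2\},\qquad\{e_1,\ e_2+e_3\},\qquad\{e_1,\ e_3\}.
\]
Let $\Gamma$ be the union of the sets $\overline{C_x}\cap\overline{C_{x'}}$ over the marked pairs $\{x,x'\}$, with closures taken in $\Delta$. By \eqref{eq:pent}, the last two pairs contribute nothing, and $\Gamma=\Delta\cap\{\ell_2=0,\ \ell_1\geq0\}$. Thus $\Gamma$ is closed in $M$ and homeomorphic to $[0,1)$.

\begin{Lem}\label{lem:square}
Suppose that the four types $x,\ x+y,\ x+y+y',\ x+y'$ belong to $\mc T$. Then an even number of the four cyclically consecutive pairs are marked.
\end{Lem}
\begin{proof}
If $y$ and $y'$ are linearly dependent, each pair of distinct types occurs an even number of times. Otherwise the four types are distinct and have sum zero. Then an even number of them have the form $e_i$. This number is not four, because the $e_i$ are independent. It is not zero, because any four of the $e_i+e_{i+1}$ are independent. So it is two, and the other two types must have a sum with exactly two nonzero entries. Hence the four types form one of the sets
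\[
\Pi_i=\{e_{i-1},\ e_{i-1}+e_i,\ e_i+e_{i+1},\ e_{i+1}\}.
\]
The marked pairs are the pairs in $\Pi_2$ that contain $e_1$. So exactly two consecutive pairs are marked if $i=2$. If $i\neq2$, then $\Pi_i\cap\Pi_2$ has one element, and no pair is marked.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Suppose that $h$ is a homeomorphism from $M$ onto a real algebraic set $X\subset\R^k$. We obtain a contradiction in three steps.

\textit{Step I: the surface and its types.} Let $O\subset X$ be the set where all the $\psi_i$ are odd. It is Zariski constructible by (C3). By Lemma~\ref{lem:signs} and the topological invariance of dimension, $Z=h(\Delta)$ is the closure of the set of points where $O$ has local dimension two. So $Z$ is a closed semialgebraic set and a topological surface, and it differs from $O$ by a set of dimension at most one. The set $h(C_x)$ is the interior in $Z$ of the set where $\psi_i\equiv1+2x_i\pmod4$ for all $i$. Hence the sets $h(C_x)$ and $h(\Gamma)$ are semialgebraic. We assign the type $x$ to the points of $h(C_x)$.

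Let $Y$ be the union of the two-dimensional irreducible components of the Zariski closure of $O$. Choose an algebraic set $C$ of dimension at most one such that $Y\setminus C=Z\setminus C$ is nonsingular and all its points have a type. By (C3), we can enlarge $C$ so that, on each irreducible component of $Y\setminus C$, each function $(-1)^{x_i}$ is the sign of a polynomial.

Resolution of singularities \cite{Hi}, applied to the projective closure of $Y$, gives a compact nonsingular real surface $\widetilde Y$ and a regular map $\pi:\widetilde Y\to\PP^k(\R)$ with two properties. First, the preimage $D$ of the union of $C$ and the hyperplane at infinity is a union of nonsingular curves with normal crossings. Second, $\pi$ maps $\widetilde Y\setminus D$ isomorphically onto $Z\setminus C$. Pull the types back to $\widetilde Y\setminus D$. Near a crossing point of $D$, each $(-1)^{x_i}$ is the sign of a unit times a Laurent monomial in the two local coordinates. So the types of the four quadrants, in cyclic order, have the form
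\begin{equation}\label{eq:quadrants}
x,\quad x+y,\quad x+y+y',\quad x+y' .
\end{equation}

\textit{Step II: an even count.} Take $R$ large. Put
\[
\widetilde K=\{\|\pi\|=R\},\qquad\widetilde N=\{\|\pi\|\geq R\}\subset\widetilde Y,
\]
where $\widetilde N$ includes the points over infinity. Then $\widetilde N$ is a compact surface with boundary $\widetilde K$. The curve $\widetilde K$ is transverse to $D$ and contains no crossing point. Since $h(\overline{C_0})$ is compact, all the types that occur in $\widetilde N$ belong to $\mc T$.

The crossing points cut $D\cap\widetilde N$ into arcs and circles. Along each of these, the unordered pair of types on the two sides is constant. The arcs whose pair is marked form a finite graph. By \eqref{eq:quadrants} and Lemma~\ref{lem:square}, this graph has even valence at every crossing point. Hence it has an even number of endpoints on $\widetilde K$.

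\textit{Step III: an odd count.} Put $K_R=Z\cap\{\|\cdot\|=R\}$. By semialgebraic triviality, a neighborhood of $K_R$ in the surface $Z$ is homeomorphic to $K_R\times\R$. So $K_R$ has exactly two half-branches at each point. The map $\pi:\widetilde K\to K_R$ is a continuous semialgebraic map of compact curves, and it is bijective outside finite sets. The two half-branches of $\widetilde K$ at a point map to the two half-branches of $K_R$ at its image. It follows that $\pi:\widetilde K\to K_R$ is a bijection.

Now let $p\in\widetilde K$. Since $\pi$ is proper and $\pi^{-1}(\pi(p))=\{p\}$, the types that accumulate at $\pi(p)$ are exactly those that accumulate at $p$. So $p$ is an endpoint of the graph of Step II if and only if $\pi(p)\in h(\Gamma)$. But $h(\Gamma)$ is a closed semialgebraic subset of $\R^k$ homeomorphic to $[0,1)$. It meets every sufficiently large sphere in exactly one point. Thus the graph has exactly one endpoint on $\widetilde K$, which contradicts Step II.
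\end{proof}


\end{document}
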